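\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
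\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tpsi}{\widetilde{\psi}}
\newcommand{\htimes}{\mathbin{\widehat\otimes}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{$L$-functions of geometric towers over Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $T$-adic $L$-function of a $\Z_p^e$-tower coming from algebraic geometry in characteristic $p$ is a quotient of two Fredholm series over the Iwasawa algebra. For $\Z_p$-towers of curves this is a conjecture of Wan. The proof works in any dimension, and over any complete noetherian local ring with finite residue field of characteristic $p$, including rings in which $p$ is nilpotent.
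\end{abstract}

\maketitle

\section{Introduction}

This article concerns the $L$-function
\[ L(X,\tau,s):=\prod_{x\in|X|}\det\bigl(1-\tau(\Fr_x)s^{\deg x}\bigr)^{-1}\in 1+sR[\![s]\!] \]
of a continuous representation $\tau:\pi_1(X)\rightarrow\GL_n(R)$. Here $X$ is a smooth connected variety over a finite field $\F_q$ of characteristic $p$, and $\Fr_x$ is the arithmetic Frobenius. The ring $(R,\fm)$ is a \emph{coefficient ring}, that is, a complete noetherian local ring with finite residue field of characteristic $p$.

The basic example comes from a tower of \'etale covers of $X$ with Galois group $\Z_p^e$. The universal character $(a_i)\mapsto\prod(1+T_i)^{a_i}$ takes values in $\Z_p[\![T_1,\ldots,T_e]\!]$, and its $L$-function is the \emph{$T$-adic $L$-function} $L(T,s)$ of the tower~\cite{liu-wan,wan-class}. It interpolates the $L$-functions of all characters of the tower, and it is the main tool for studying the zeta functions of the layers.

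When $R$ is the ring of integers of a $p$-adic field, $L(X,\tau,s)$ need not be meromorphic~\cite{wan96}. Dwork conjectured that it is meromorphic for representations coming from geometry~\cite{dwork73}. Wan proved this for the pure slope parts of overconvergent $\sigma$-modules~\cite{wan99,wan-higher,wan-one}. For a unit root part of rank one, Grosse-Kl\"onne~\cite{gk} extended Wan's theorem to a meromorphic function on the product of the affine line and the rigid analytic weight space.

The rigid analytic weight space omits the characteristic $p$ points of the Iwasawa algebra, and these points control the characters of large order. To include them one needs an integral statement. For $a\in R$, put $\ord(a):=\sup\{k:a\in\fm^k\}$. A \emph{Fredholm series} is a series $1+\sum_{k\geq1}a_ks^k$ with $\ord(a_k)/k\rightarrow\infty$, and a quotient of two Fredholm series is \emph{meromorphic over $R$}. Wan conjectured that $L(T,s)$ is meromorphic over $\Z_p[\![T]\!]$ for $\Z_p$-towers of curves coming from algebraic geometry~\cite{wan-towers}. For arbitrary towers there is a continuation to the closed unit disc~\cite{crew-l,emerton-kisin}. Continuation to the whole line is known for certain explicit Artin--Schreier--Witt towers~\cite{liu-wan,dwx}, and for the Igusa tower by way of overconvergent modular forms~\cite{coleman,aip}.

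We call a $p$-adic representation of $\pi_1(X)$ \emph{geometric} if its convergent unit root $F$-isocrystal is a subquotient of the convergent $F$-isocrystal underlying an overconvergent one. A quotient of $\pi_1(X)$ is \emph{geometric} if it is a quotient of the image of a geometric representation. No condition is placed on ranks, and no ordinarity is assumed.

\begin{thm}\label{thm:towers}
The $T$-adic $L$-function of a geometric $\Z_p^e$-tower over $X$ is meromorphic over $\Z_p[\![T_1,\ldots,T_e]\!]$. If $X$ is a curve, it suffices that the tower be geometric over a dense open subset.
\end{thm}

This proves Wan's conjecture. Indeed, suppose that a tower of curves is cut out by the $p$-adic \'etale cohomology of a smooth proper variety over the function field. Over a dense open subset, that cohomology corresponds to the unit root part of the relative crystalline cohomology~\cite[II.5]{illusie}, and the latter is overconvergent~\cite{lazda,ambrosi}.

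Theorem~\ref{thm:towers} is a special case of the following result, which also applies to universal deformations of representations of non-abelian geometric quotients.

\begin{thm}\label{thm:main}
Let $R$ be any coefficient ring, and let $\tau:\pi_1(X)\rightarrow\GL_n(R)$ be a continuous representation which factors through a geometric quotient. Then $L(X,\tau,s)$ is meromorphic over $R$.
\end{thm}

We first adjoin coordinates for the slope filtration to the usual ring of overconvergent functions. Frobenius acts on these coordinates by a contraction. In rank one this is a form of Wan's limiting module~\cite{wan-one}. Since $\tau$ is only defined on the monodromy group, we must then reduce the structure group without leaving the enlarged ring. We do so by a decompletion argument with a left inverse of Frobenius, in the manner of Cherbonnier--Colmez~\cite{cc}.

That construction inverts $p$, so it does not see the $p$-torsion of $R$. When $p$ is nilpotent, we instead average against elements of trace one and approximate $\fm$-adically, keeping track of poles. Such averaging is due to Tate and Sen. It was carried out in families by Berger--Colmez~\cite{bc}, and for coefficients whose topology is not $p$-adic by Bellovin~\cite{bellovin}.

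In the last section we deduce the theorems from two trace formulas, and we show that the small slopes in a geometric $\Z_p$-tower stabilize at the boundary of weight space. Two lemmas on coefficient rings are proved in Appendix~\ref{appendix}.

\section{Classical rings of Dwork theory}\label{sec:classical}

Let $E/\Q_p$ be a finite Galois extension with ring of integers $\cO$ and uniformizer $\varpi$. We write norms additively, with $v(p)=1$. The valuation of a tuple or matrix is the minimum over its entries. For a $\Z_p$-algebra $B$, put $B_\cO:=B\otimes_{\Z_p}\cO$ and $B_E:=B\otimes_{\Z_p}E$. Operators on $B$ are extended linearly over any ring of coefficients. Our $F$-isocrystals are taken with respect to the absolute Frobenius and have coefficients in $E$.

Let $S:=\Z_p[t_1,\ldots,t_d]^\dagger$ be the ring of overconvergent series, let $\hS$ be its $p$-adic completion, and let $\sigma(t_i):=t_i^p$. The ring $S$ is noetherian, the pair $(S,p)$ is henselian, and $S\rightarrow\hS$ is faithfully flat~\cite{etesse}. A finite \'etale cover $Y$ of $\A^d:=\A^d_{\F_p}$ therefore lifts to a finite \'etale $S$-algebra $S_Y$, with completion $\hS_Y$, and $\sigma$ extends uniquely to both rings. By the Quillen--Suslin theorem and Nakayama's lemma, $S_Y$ is free over $S$.

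We have $\hS_Y=\bigoplus_{0\leq\nu_i<p}t^\nu\sigma(\hS_Y)$. The \emph{Dwork operator} is defined by $\psi(\sum t^\nu\sigma(f_\nu)):=f_0$. It satisfies
\[ \psi(f\sigma(g))=\psi(f)g,\qquad\psi(1)=1. \]
On $\hS$ it is given by $\sum a_\nu t^\nu\mapsto\sum a_{p\nu}t^\nu$.

Let $\rho:\pi_1(\A^d)\rightarrow\GL_r(\cO)$ be continuous, and put $G:=\pi_1(\A^d)/\ker\rho$. For $m\geq0$, let $G_m\subset G$ be the kernel of $\rho$ modulo $p^m$, and let $Y_m$ be the cover with group $G/G_m$. Let $\tS$ be the $p$-adic completion of $\bigcup_mS_{Y_m}$. It carries commuting actions of $\sigma$ and $G$, and $(\tS/p^k)^{G_m}=S_{Y_m}/p^k$.

For $x\in\F_{p^m}^d$, evaluation at the Teichm\"uller lift $[x]$ extends to a homomorphism $\widetilde x:\tS\rightarrow W(\overline\F_p)$. The Frobenius element $\Fr_{x,m}\in G$ is characterized by
\begin{equation}\label{eq:frob}
\widetilde x\circ\sigma^m=\widetilde x\circ\Fr_{x,m}.
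\end{equation}
For a square matrix $w$ over a ring on which $\sigma$ acts, we write
\[ w_m:=\sigma^{m-1}(w)\cdots\sigma(w)w. \]

We use the following known results.

\begin{proposition}\label{prop:known}
Let $X$ be smooth and connected of dimension $d$ over $\F_p$.
\begin{enumerate}
\item \textup{(\cite[Proposition 4.1.1]{katz73}, \cite{crew-f})} Continuous $E$-representations of $\pi_1(X)$ are equivalent to convergent unit root $F$-isocrystals. For $X=\A^d$, a lattice $\rho$ as above corresponds to a finite projective, hence free, $\hS_\cO$-module with bijective linearized Frobenius. If $u$ is the matrix of Frobenius in any basis, there is $\Pi\in\GL_r(\tS_\cO)$ with
\begin{equation}\label{eq:period}
\sigma(\Pi)=u^{-1}\Pi,\qquad\gamma(\Pi)=\Pi\rho(\gamma)\quad(\gamma\in G).
\end{equation}
\item \textup{(\cite{katz79}, \cite[\S\S3--4]{kedlaya-notes})} The Newton polygon of a convergent $F$-isocrystal is constant on a dense open subset. Where it is constant, there is a filtration by subobjects with isoclinic graded pieces of increasing slopes. Passage to graded pieces is exact.
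\item \textup{(\cite{kedlaya-covers})} Some dense open subset of $X$ is finite \'etale over $\A^d$.
\end{enumerate}
\end{proposition}

\section{Rings with contracting variables}\label{sec:rings}

In this section and the next, $\cE$ is an overconvergent $F$-isocrystal on $\A^d$ with constant Newton polygon. We assume that its slopes lie in $v(E^\times)$ and that $0$ is one of them. We fix a lattice $\rho:G\hookrightarrow\GL_r(\cO)$ in the representation attached to the graded piece of slope $0$.

\begin{definition}
Let $Z=(Z_1,\ldots,Z_N)$ be variables, let $\cR$ be a commutative Banach $E$-algebra, and let $Y\rightarrow\A^d$ be finite \'etale. Fix a basis $\{e_i\}$ of $S_Y$ over $S$. For a series $f=\sum a_{i,\nu,\alpha}e_it^\nu Z^\alpha$ with coefficients in $\cR$, and for $b\geq0$, put
\[ v_b(f):=\inf\bigl(v(a_{i,\nu,\alpha})-b|\nu|-b|\alpha|\bigr). \]
Let $\cA_{Y,\cR}$ be the ring of series with $v_b(f)>-\infty$ for some $b>0$. We omit $Y$ when $Y=\A^d$, with basis $\{1\}$, and we omit $\cR$ when $\cR=E$. We write $\cA^\circ:=\cO[t,Z]^\dagger\subset\cA$.
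\end{definition}

The function $b\mapsto v_b(f)$ is concave and non-increasing, so $v_b(f)=v_0(f)-O(b)$ as $b\rightarrow0$. Applying this to the structure constants of $S_Y$ gives a constant $C$ such that
\begin{equation}\label{eq:mult}
v_b(fg)\geq v_b(f)+v_b(g)-Cb
\end{equation}
for all sufficiently small $b$, independently of $f$ and $g$. In particular, elements with $v_0>1$ may be substituted into any power series whose coefficients in degree $m$ have valuation at least $-m$, such as $\exp$ and $\log$.

\subsection{The slope filtration}

\begin{proposition}\label{prop:presentation}
For every $M\geq1$ there are $N\geq0$, $\Psi\in(\varpi\cA^\circ)^N$, $\zeta\in(\varpi\hS_\cO)^N$ and $U\in\GL_r(\cA^\circ)$ such that
\begin{enumerate}
\item $\zeta=\sigma(\Psi(t,\zeta))$;
\item $u:=U(t,\zeta)$ is a matrix of Frobenius on the module attached to $\rho$;
\item the reduction of $U$ modulo $p^M$ does not involve $Z$.
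\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\cE$ as a finite projective $S_E$-module with a $\sigma$-linear Frobenius. Choose $c_i\in E$ whose valuations are the slopes in increasing order, taking $c_{i_0}=1$ for the slope $0$. Let $c$ be the block scalar matrix with blocks $c_i$.

By Proposition~\ref{prop:known}, $\cE\otimes\hS_E$ has a basis $\widehat{\mathbf e}$ adapted to the slope filtration in which the diagonal blocks of Frobenius are $c_iu_i$, with $u_i$ invertible over $\hS_\cO$ and $u_{i_0}$ attached to $\rho$. Multiplying the $i$th block of the basis by $p^{iL}$, for $L$ large, makes the blocks above the diagonal as small as we wish.

Now approximate $\widehat{\mathbf e}$ by a tuple $\mathbf e$ in $\cE$. If the approximation is close enough, $\mathbf e$ is a basis of $\cE$ by faithful flatness. In this basis Frobenius has matrix $Vc$, where $V$ is invertible over $S_\cO$ and block diagonal modulo $p^M$.

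Let $n(Z)$ be the generic block lower unipotent matrix, with $N$ entries $Z$ below the diagonal blocks. We factor the change of basis, which is close to $1$, as
\[ \widehat{\mathbf e}=\mathbf e\,n(z)\,g. \]
Here $z\equiv0\pmod\varpi$, and $g\equiv1\pmod\varpi$ is block upper triangular. The basis $\mathbf e\,n(z)$ is then adapted to the filtration, and it spans the same lattices as $\widehat{\mathbf e}$ in the graded pieces. Put $\zeta:=\sigma(z)$. The matrix of Frobenius in this basis is
\begin{equation}\label{eq:triangular}
n(z)^{-1}\cdot V\,c\,n(\zeta)c^{-1}\cdot c,
\end{equation}
so this matrix is block upper triangular.

Since the slopes increase, $c\,n(Z)c^{-1}\equiv1\pmod\varpi$. Gaussian elimination over $\cA^\circ$ therefore gives a unique factorization
\[ V\,c\,n(Z)c^{-1}=n(\Psi)\,H \]
with $H$ invertible and block upper triangular, and $\Psi\equiv0\pmod\varpi$. Modulo $p^M$ the matrix $V$ normalizes the lower unipotent group, so $H\equiv V\pmod{p^M}$. Let $U$ be the $i_0$th diagonal block of $H$. This gives (3). Setting $Z=\zeta$ and comparing with \eqref{eq:triangular}, we obtain $z=\Psi(t,\zeta)$ and (2) from the uniqueness of the factorization.
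\end{proof}

Given these data, we write $\ev:\cA_{Y,\cR}\rightarrow\hS_Y\htimes_{\Z_p}\cR$ for evaluation at $Z=\zeta$. It does not decrease $v_0$, and it commutes with automorphisms of $Y$ over $\A^d$.

The next lemma is a form of the logarithmic decay studied by Dwork--Sperber~\cite{ds}.

\begin{lemma}\label{lemma:logdecay}
There is a constant $C$ such that for all $k\geq1$, the entries of $u^{-1}$ modulo $p^k$ are polynomials of degree at most $C^k$.
\end{lemma}

\begin{proof}
The tuple $\zeta$ is the fixed point of the contraction $\zeta'\mapsto\Psi(t^p,\sigma\zeta')$ of $(\varpi\hS_\cO)^N$. Choose $C_0$ such that every monomial of $\Psi(t^p,Z)$ whose coefficient is exactly divisible by $\varpi^a$ has degree at most $C_0a$ in $t$. Note that $a\geq1$. Put $\Lambda:=p+C_0$, and consider the closed set of series $\sum_{k\geq1}\varpi^kf_k$ with $f_k\in\cO[t]$ of degree at most $\Lambda^k$.

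The contraction preserves tuples of such series. Indeed, a typical term of the image is $\varpi^k$, with $k=a+\sum k_i$ and all $k_i\geq1$, times a polynomial of degree at most
\[ C_0a+p\sum\Lambda^{k_i}\leq C_0k+p\Lambda^{k-1}\leq\Lambda^k. \]
Hence the entries of $\zeta$ lie in this set. Substituting them into $U^{-1}\in\Mat_r(\cA^\circ)$ gives degree at most $O(k)+\Lambda^k$ modulo $\varpi^k$.
\end{proof}

\subsection{Decompletion}

We extend the Dwork operator to $\cA_{Y,\cR}$ by
\[ \tpsi(f):=\psi\bigl(f|_{Z\mapsto\Psi(t^p,Z)}\bigr), \]
where $\psi$ is applied to the coefficient of each $Z^\alpha$.

\begin{lemma}\label{lemma:psi}
We have $\ev\circ\tpsi=\psi\circ\ev$. There is a constant $C$ such that for all sufficiently small $b$, all $k\geq0$ and all $f$,
\[ v_b(\tpsi^kf)\geq v_{b/p^k}(f)-Cb. \]
\end{lemma}

\begin{proof}
Write $f|_{Z\mapsto\Psi(t^p,Z)}=\sum f_\alpha Z^\alpha$. Since $\zeta=\Psi(t^p,\sigma\zeta)$, we have $\ev f=\sum f_\alpha\sigma(\zeta)^\alpha$. Thus $\psi(\ev f)=\sum\psi(f_\alpha)\zeta^\alpha$, which is the first claim.

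Let $v'$ be defined like $v_b$, but with weight $b/p$ on $t$ and weight $b$ on $Z$. For small $b$ we have $v'(\Psi(t^p,Z))\geq0$, so $v'(\sum f_\alpha Z^\alpha)\geq v_{b/p}(f)$. Since $S_Y$ is \'etale, $e_i=\sum_lc_{il}\sigma(e_l)$ for some $c_{il}\in S$, and
\[ \psi(ge_i)=\sum_l\psi(gc_{il})e_l \]
for any series $g$ in $t$ and $Z$. For such series $v_b(\psi g)\geq v'(g)$, and multiplication by $c_{il}$ lowers $v'$ by $O(b)$. This proves the estimate for $k=1$. The general case follows, after doubling $C$, because $\sum_ib/p^i\leq2b$.
\end{proof}

We call a tuple of power series over $E$ \emph{moderate} if it has no constant term and its coefficients in total degree $m$ have valuation at least $1-m$. Equivalently, $p^{-1}\Theta(pX)$ has integral coefficients and no constant term. Moderate series are thus stable under composition, and under inversion when the linear term is the identity. The entries of the matrix series $\exp(X)-1$ and $\log(1+X)$ are moderate.

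\begin{proposition}\label{prop:decompletion}
Let $\Theta(X,X')$ be moderate with $\Theta(0,X')=0$, and let $M\geq3$. Let $\lambda$ be a tuple in $\cA_Y$ with $v_0(\lambda)\geq M$. Suppose that a tuple $y$ in $p^M\hS_{Y,\cO}$ satisfies
\[ \sigma(y)=y+\Theta(\ev\lambda,y). \]
Then $y=\ev\eta$ and $\sigma(y)=\ev\eta'$ for some tuples $\eta,\eta'$ in $\cA_Y$ with $v_0(\eta),v_0(\eta')\geq M-1$.
\end{proposition}

\begin{proof}
Let $C$ serve for both \eqref{eq:mult} and Lemma~\ref{lemma:psi}. Fix a small $b>0$ with $Cb\leq\frac12$ and $v_b(\lambda)\geq M-\frac12$. Let $\cB$ be the set of tuples $\eta$, of the same length as $y$, with $v_b(\eta)\geq M-1$.

The set $\cB$ is compact for coefficientwise convergence, and its coefficients tend to zero uniformly. Hence $\ev$ is continuous on $\cB$, and $\ev(\cB)$ is $p$-adically closed. We show that $y$ lies in its closure.

Every monomial of $\Theta(\lambda,\eta)$ contains an entry of $\lambda$. For $\eta\in\cB$, a term of degree $m$ therefore has
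\[ v_b\geq M-\tfrac12+(m-1)(M-2-Cb). \]
So $\Theta(\lambda,\eta)$ converges in $\cA_Y$, and $v_b(\Theta(\lambda,\eta))\geq M-\frac12$.

Suppose that $\eta\in\cB$ satisfies $v(y-\ev\eta)\geq L$, where $L\geq M$. We may start with $\eta=0$ and $L=M$. A term of $\Theta$ involving $X'$ has degree $m\geq2$. Replacing $y$ by $\ev\eta$ changes it by an element of valuation at least $L+(m-1)(M-2)\geq L+1$.

Applying $\psi$ to the equation for $y$ and iterating, we find that for every $k$,
\[ y=\psi^ky+\sum_{i=1}^k\psi^i\Theta(\ev\lambda,y). \]
Choose a tuple $y'$ in $S_{Y,\cO}$ with $v(y-y')\geq L+1$. Then $v_0(y')\geq M$, so $v_{b/p^k}(y')\geq M-\frac12$ for some $k$. By Lemma~\ref{lemma:psi},
\[ \eta^+:=\tpsi^ky'+\sum_{i=1}^k\tpsi^i\Theta(\lambda,\eta) \]
lies in $\cB$ and satisfies $v(y-\ev\eta^+)\geq L+1$.

It follows that $y=\ev\eta$ for some $\eta\in\cB$. We take $\eta':=\eta+\Theta(\lambda,\eta)$.
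\end{proof}

\section{Frobenius matrices for families}

We now attach a matrix of functions on $\A^d$ to a representation $\tau$ of $G$. There are two constructions, according as $p$ is invertible or nilpotent in the coefficients.

\subsection{Coefficients in which $p$ is invertible}

The group $G$ is a $p$-adic Lie group, and $\Lie G$ is a $\Q_p$-subspace of $\Mat_r(E)$. In this subsection we assume that
\begin{equation}\label{eq:inj}
\Lie G\otimes_{\Q_p}E\rightarrow\Mat_r(E)\quad\text{is injective.}
\end{equation}
This can be arranged without changing $G$. If we replace $\cE$ by the sum of its conjugates under $\Gal(E/\Q_p)$, the representation of slope $0$ becomes the base change to $E$ of a faithful $\Q_p$-representation of $G$.

\begin{proposition}\label{prop:generic}
Let $\cR$ be a commutative Banach $E$-algebra and let $\tau:G\rightarrow\GL_n(\cR)$ be continuous. If $M$ in Proposition~\ref{prop:presentation} is large enough, there is a square matrix $W$ over $\cA_\cR$ such that $w:=\ev W$ satisfies
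\[ \tr w_m([x])=\tr\tau(\Fr_{x,m})\qquad(m\geq1,\ x\in\F_{p^m}^d). \]
\end{proposition}

\begin{proof}
\emph{Extending $\tau$.} Let $\fg$ be the intersection of $\Mat_r(\cO)$ with the image of \eqref{eq:inj}, and choose an $\cO$-module $\fq$ with $\Mat_r(\cO)=\fq\oplus\fg$. Let $M\geq3$ and $B:=\tS_\cO$. By the Campbell--Hausdorff formula,
\[ \cG:=\exp(p^M\fg\otimes_\cO B) \]
is a group. It is normalized by $\rho(G)$, and it is stable under $\sigma$ and the Galois action.

The map $\tau$ is locally analytic. Indeed, on a small uniform subgroup with ordered basis $\{\gamma_i\}$ it is given by $\prod\gamma_i^{a_i}\mapsto\prod\exp(a_i\log\tau(\gamma_i))$; see~\cite{lazard}. By \eqref{eq:inj}, its derivative extends to an $\cO$-linear homomorphism of Lie algebras $d\tau:\fg\rightarrow\Mat_n(\cR)$. We take $M$ so large that
\begin{itemize}
\item $\rho(G_M)=\exp(\Lie G\cap p^M\Mat_r(\cO))$;
\item $d\tau$ has valuation at least $2$ on $p^{M-1}\fg$;
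\item $\tau=\exp\circ\,d\tau\circ\log\circ\rho$ on $G_M$.
\end{itemize}
Then $\tau^{\an}(\exp\xi):=\exp(d\tau(\xi))$ defines a homomorphism $\cG\rightarrow\GL_n(\tS\htimes_{\Z_p}\cR)$. It commutes with $\sigma$ and the Galois action, and it carries conjugation by $\rho(\gamma)$ to conjugation by $\tau(\gamma)$.

\emph{Reducing the structure group.} The map $(y,\xi)\mapsto\exp(y)\exp(\xi)-1$ on $\fq\oplus\fg$ is moderate, and its linear term is the identity. Hence every element of $1+p^M\Mat_r(B)$ is uniquely of the form $\exp(y)g$, with $y\in p^M\fq\otimes B$ and $g\in\cG$. We call $y$ its $\fq$-coordinate. The $\fq$-coordinate of $\exp(\lambda)\exp(y)$ is $y+\Theta(\lambda,y)$, where $\Theta$ is moderate and $\Theta(0,y)=0$.

Put $Y:=Y_M$ and $\Delta:=G/G_M$, and let $\Pi$ be as in \eqref{eq:period}. Since $\Pi$ is fixed by $G_M$ modulo $p^M$, we may choose $h\in\GL_r(S_{Y,\cO})$ with $h\equiv\Pi\pmod{p^M}$. Write
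\[ h^{-1}\Pi=\exp(y)g. \]
For $\gamma\in G_M$ we have $\rho(\gamma)\in\cG$, so uniqueness gives $\gamma(y)=y$ and $\gamma(g)=g\rho(\gamma)$. In particular, $y$ has coordinates in $p^M\hS_{Y,\cO}$.

By \eqref{eq:period} and Proposition~\ref{prop:presentation}(3), $\sigma(h)^{-1}U^{-1}h\equiv1\pmod{p^M}$. Let $\lambda\in\Mat_r(\cA_Y)$ be the logarithm of this matrix, so that $v_0(\lambda)\geq M$. We have $\sigma(h^{-1}\Pi)=\exp(\ev\lambda)h^{-1}\Pi$, and taking $\fq$-coordinates gives
\[ \sigma(y)=y+\Theta(\ev\lambda,y). \]
Let $\eta$ and $\eta'$ be given by Proposition~\ref{prop:decompletion}.

For $\gamma\in G$, put
\[ g_\gamma:=\rho(\gamma)\gamma(g)\rho(\gamma)^{-1}=\rho(\gamma)\exp(-\gamma y)\gamma(h)^{-1}\Pi\in\cG. \]
For $\gamma,\delta\in G$, the element $\sigma(g_\gamma)g_\delta^{-1}\in\cG$ is the image under $\ev$ of
\begin{equation}\label{eq:cocycle}
\rho(\gamma)\exp(-\gamma\eta')\,\gamma(\sigma h)^{-1}\,U^{-1}\,\delta(h)\exp(\delta\eta)\rho(\delta)^{-1}\in\Mat_r(\cA_Y).
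\end{equation}
Because $\gamma(h)\equiv h\rho(\gamma)\pmod{p^M}$, the matrix \eqref{eq:cocycle} is congruent to $1$ modulo $p^{M-1}$. Take its logarithm and project to $\fg$ along $\fq$. The result is an element $\ell\in\fg\otimes\cA_Y$ with $v_0(\ell)\geq M-1$ and $\ev\ell=\log(\sigma(g_\gamma)g_\delta^{-1})$. Hence $\tau^{\an}(\sigma(g_\gamma)g_\delta^{-1})=\ev\exp(d\tau(\ell))$ has entries in $\ev(\cA_{Y,\cR})$.

\emph{Descending to $\A^d$.} Put $P:=\tau^{\an}(g)$ and
\[ P_\gamma:=\gamma(P)\tau(\gamma)^{-1}=\tau(\gamma)^{-1}\tau^{\an}(g_\gamma). \]
The matrix $P_\gamma$ depends only on the image of $\gamma$ in $\Delta$, and $\delta(P_\gamma)=P_{\delta\gamma}\tau(\delta)$. By the preceding paragraph, $\sigma(P_\gamma)P_\delta^{-1}$ has entries in $\ev(\cA_{Y,\cR})$.

Let $\{e_i^*\}$ be the basis of $S_Y$ dual to $\{e_i\}$ for the trace form. For $\gamma,\delta\in\Delta$, the sum $\sum_i\gamma(e_i)\delta(e_i^*)$ is $1$ if $\gamma=\delta$ and $0$ otherwise. Let $P'$ be the block column and $P''$ the block row with blocks
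\[ P'_i:=\sum_{\gamma\in\Delta}\gamma(e_i)P_\gamma,\qquad P''_i:=\frac1{|\Delta|}\sum_{\delta\in\Delta}\delta(e_i^*)P_\delta^{-1}. \]
Then $P''P'=1$, and for $\gamma\in G$ we have $\gamma(P')=P'\tau(\gamma)$ and $\gamma(P'')=\tau(\gamma)^{-1}P''$.

The matrix $w:=\sigma(P')P''$ is fixed by $G$ and has entries in $\ev(\cA_{Y,\cR})$. Averaging a preimage over $\Delta$ gives a matrix $W$ over $\cA_\cR$ with $\ev W=w$. Finally $w_m=\sigma^m(P')P''$, so by \eqref{eq:frob},
\[ \tr w_m([x])=\tr\bigl(\widetilde x(P')\tau(\Fr_{x,m})\widetilde x(P'')\bigr)=\tr\tau(\Fr_{x,m}).\qedhere \]
\end{proof}

\subsection{Coefficients in which $p$ is nilpotent}

In this subsection $C$ denotes a constant which may change from line to line, but which does not depend on $m$ or $k$.

We need to measure poles in the tower. The domain $\tS/p$ is algebraic over $\F_p[t]$. For $f\in\tS/p$, let $\deg f$ be the maximum of $0$ and the numbers $-\mathrm v(f)$, where $\mathrm v$ runs over the valuations extending $-\deg$ on $\F_p(t)$.

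The Frobenius lift $\sigma$ gives a ring homomorphism $\tS\rightarrow W(\tS)$ with ghost components $(f,\sigma f,\ldots)$, and hence a homomorphism
\[ \tS\rightarrow W(\tS/p),\qquad f\mapsto(f_{(0)},f_{(1)},\ldots). \]
It commutes with $G$ and with Frobenius, and it sends $t_i$ to $[t_i]$. We put
\[ \deg_k(f):=\max_{i<k}p^{-i}\deg f_{(i)}. \]
This is $G$-invariant and depends only on $f$ modulo $p^k$. The Witt polynomials are isobaric, so
\[ \deg_k(f\pm g)\leq\max(\deg_kf,\deg_kg),\qquad\deg_k(fg)\leq\deg_kf+\deg_kg. \]
We also have $\deg_k(\sigma f)=p\deg_kf$. For matrices we take the maximum over the entries.

For $f\in\hS$, the number $\deg_kf$ is the usual degree of $f$ modulo $p^k$, with the degree of $0$ taken to be $0$. The inequalities give one bound. For the other, they reduce us to the case $f=p^ig$, with $i<k$ and $g$ homogeneous and nonzero modulo $p$. Then $f_{(i)}=\overline g^{\,p^i}$, and the claim follows.

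\begin{lemma}\label{lemma:trace-one}
Fix $j\geq1$. There are elements $\alpha_m\in S_{Y_m}/p^j$ with $\alpha_0=1$,
\[ \Tr_{G_m/G_{m+1}}(\alpha_{m+1})=\alpha_m,\qquad\deg_j\alpha_m\leq C^m. \]
\end{lemma}

\begin{proof}
It suffices to find $\beta_m\in S_{Y_{m+1}}/p^j$ with trace $1$ under $G_m/G_{m+1}$ and $\deg_j\beta_m\leq C^{m+1}$, since we may then put $\alpha_m:=\beta_0\cdots\beta_{m-1}$. For $m=0$ we use the surjectivity of the trace for a finite \'etale cover. Let $m\geq1$.

Using a $\Z_p$-basis of $\cO$, we regard $\Pi$, $u$ and $\rho(\gamma)$ as larger matrices over $\tS$, $\hS$ and $\Z_p$. Equation \eqref{eq:period} gives $p\deg_k\Pi\leq\deg_k(u^{-1})+\deg_k\Pi$. Hence $\deg_k\Pi\leq C^k$, by Lemma~\ref{lemma:logdecay}.

For $\gamma\in G_m$, write $\rho(\gamma)=1+p^m\xi_\gamma$. The map $\gamma\mapsto\overline\xi_\gamma$ embeds $G_m/G_{m+1}$ in the additive group of matrices over $\F_p$. Taking $m$th Witt components in $\gamma(\Pi)=\Pi+p^m\Pi\xi_\gamma$ gives
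\[ \gamma(\Pi_{(m)})=\Pi_{(m)}+\sigma^m(\overline\Pi)\,\overline\xi_\gamma. \]
Thus $\theta:=\sigma^m(\overline\Pi)^{-1}\Pi_{(m)}$ satisfies $\gamma(\theta)=\theta+\overline\xi_\gamma$. Its entries lie in $S_{Y_{m+1}}/p$ and have degree at most $C^m$.

Choose entries $\theta_1,\ldots,\theta_l$ such that the corresponding entries of $\overline\xi_\gamma$ identify $G_m/G_{m+1}$ with $\F_p^l$. The number $l$ is bounded independently of $m$. Since $\sum_{a\in\F_p}(X+a)^{p-1}=-1$, the element $\overline\beta:=\prod_i(-\theta_i^{p-1})$ has trace $1$.

Let $\beta'$ be the $p^j$th power of a lift of $\overline\beta$ to $S_{Y_{m+1}}$. Its image in $W_j(\tS/p)$ is the Teichm\"uller lift of $\overline\beta^{\,p^j}$. So $\deg_j\beta'\leq C^m$, and $\Tr\beta'\equiv1\pmod p$. We take $\beta_m:=\beta'\sum_{i<j}(1-\Tr\beta')^i$.
\end{proof}

\begin{proposition}\label{prop:torsion}
Let $R$ be a coefficient ring with $p^jR=0$, and let $\tau:G\rightarrow\GL_n(R)$ be continuous. There is a series $w=\sum_\nu w^{(\nu)}t^\nu$ with $w^{(\nu)}\in\Mat_n(R)$ such that
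\begin{enumerate}
\item $\ord(w^{(\nu)})\geq c|\nu|^\epsilon-1$, for some $c>0$ and $0<\epsilon\leq1$;
\item $w_m([x])$ and $\tau(\Fr_{x,m})$ have the same characteristic polynomial, for all $m\geq1$ and $x\in\F_{p^m}^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $m_0$, the representation $\tau$ is trivial modulo $\fm$ on $G_{m_0}$, and every element of $G_{m_0+a}$ is a $p^a$th power in $G_{m_0}$. In $(\Z/p^j)[X]$ we have $(1+X)^{p^{a+j}}=(1+X^{p^a})^{p^j}$. Putting $m_1:=m_0+j$, we obtain
\begin{equation}\label{eq:depth}
\tau(G_m)\subset1+\fm^{p^{m-m_1}}\Mat_n(R)\qquad(m\geq m_1).
\end{equation}

By Galois descent and the Quillen--Suslin theorem, there is a matrix $\overline P\in\GL_n(R/\fm\otimes S_{Y_{m_1}})$ with $\gamma(\overline P)=\overline P\,\overline\tau(\gamma)$ for all $\gamma\in G$. Lift $\overline P$ and $\overline P^{-1}$ to matrices $Q$ and $Q'$ over $R\otimes_{\Z_p}S_{Y_{m_1}}$. For $m\geq m_1$, put
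\[ P^{(m)}:=\sum_{\gamma\in G/G_m}\gamma(\alpha_mQ)\tau(\gamma)^{-1}\pmod{\fm^{p^{m-m_1}}}. \]
This is well defined by \eqref{eq:depth}, and the $P^{(m)}$ are compatible by Lemma~\ref{lemma:trace-one}. Their limit $P$ satisfies $\gamma(P)=P\tau(\gamma)$. It reduces to $\overline P$ modulo $\fm$, so it is invertible. The matrix $w:=\sigma(P)P^{-1}$ is fixed by $G$, so modulo each power of $\fm$ it is a polynomial in $t$. Since $w_m=\sigma^m(P)P^{-1}$, part (2) follows from \eqref{eq:frob}.

Given $k\geq1$, take the least $m\geq m_1$ with $p^{m-m_1}\geq k$. Then $\deg_j\alpha_m\leq Ck^C$. Modulo $\fm^k$, the entries of $P$ are therefore $R$-linear combinations of elements of $S_{Y_m}/p^j$ with $\deg_j\leq Ck^C$. The same holds for
\[ P^{-1}\equiv\sum_{i<k}(1-Q'P)^iQ', \]
and hence for $w$. Now $w\equiv\Tr_{G/G_m}(\alpha_mw)$ modulo $\fm^k$. This expresses the entries of $w$ as $R$-linear combinations of polynomials in $t$ of degree at most $Ck^C$, which gives (1).
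\end{proof}

\begin{remark}
This subsection uses $\cE$ only through Lemma~\ref{lemma:logdecay}. The exponential growth of the poles along the tower is offset by the exponential gain in \eqref{eq:depth}, which holds because $p$ is nilpotent in $R$.
\end{remark}

\section{Meromorphic continuation}

We first prove the theorem on the torus $\Gm^d\subset\A^d$, keeping the notation above. Fredholm determinants are computed from principal minors, as in~\cite{serre,coleman}.

\begin{proposition}\label{prop:L-torsion}
If $p$ is nilpotent in the coefficient ring $R$ and $\tau:G\rightarrow\GL_n(R)$ is continuous, then $L(\Gm^d,\tau,s)$ is meromorphic over $R$.
\end{proposition}

\begin{proof}
We use the method of Dwork~\cite{dwork60}, with an estimate of the kind in~\cite{wan96}. Let $w$ be as in Proposition~\ref{prop:torsion}. The operator $\psi\circ w$ has block matrix $(w^{(p\nu-\nu')})_{\nu,\nu'\in\N^d}$.

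Consider a principal minor with indices $\nu_1,\ldots,\nu_k$, so that each multi-index occurs at most $n$ times. The function $x^\epsilon$ is subadditive, so for any permutation $\pi$,
\[ \sum_i|p\nu_i-\nu_{\pi(i)}|^\epsilon\geq(p^\epsilon-1)\sum_i|\nu_i|^\epsilon. \]
The minor therefore has order at least $c(p^\epsilon-1)\sum|\nu_i|^\epsilon-k$. It follows that $D(s):=\det(1-s\,\psi\circ w)$ is well defined and is a Fredholm series.

Dwork's trace formula states that
\[ \prod_{x\in|\Gm^d|}\det\bigl(1-w_{\deg x}([x])s^{\deg x}\bigr)^{-1}=\prod_{l=0}^dD(p^ls)^{(-1)^{d-l+1}\binom dl}. \]
It holds for a polynomial matrix $w$ with indeterminate coefficients, hence for polynomial matrices over any $\Z_p$-algebra. So it holds for our $w$ modulo each power of $\fm$. The left side is $L(\Gm^d,\tau,s)$.
\end{proof}

The second trace formula takes the variables $Z$ into account. Let $J\in\Mat_N(\varpi\cA^\circ)$ be the transpose of $\partial\Psi/\partial Z$, and put
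\[ J_{x,m}:=(\ev J)_m([x])\in\Mat_N(\varpi W(\F_{p^m})_\cO). \]
The Frobenius of $W(\F_{p^m})$ permutes the factors of this product cyclically. Thus the characteristic polynomial of $J_{x,m}$ has coefficients in $\cO$.

\begin{lemma}\label{lemma:trace}
Let $W$ be a square matrix over $\cA_\cR$, and put $w:=\ev W$ and $\Phi:=\tpsi\circ W$. Then $\det(1-s\Phi)=\sum a_ks^k$ satisfies $v(a_k)/k\rightarrow\infty$, and
\[ (p^m-1)^d\Tr(\Phi^m)=\sum_{x\in(\F_{p^m}^\times)^d}\frac{\tr w_m([x])}{\det(1-J_{x,m})}. \]
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:psi}, $v_b(\Phi f)\geq v_{b/p}(f)-O(1)$ for a fixed small $b$. So $\Phi$ is compact on the Banach module obtained by completing the polynomial vectors for $v_b$. This gives the first claim, and it shows that traces may be computed in the monomial basis.

Put $Z^{(m)}:=Z$ and $Z^{(i)}:=\Psi(t^{p^{i+1}},Z^{(i+1)})$ for $0\leq i<m$. By induction on $m$,
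\[ \Phi^mf=\psi^m\Bigl(W(t^{p^{m-1}},Z^{(m-1)})\cdots W(t,Z^{(0)})\,f(t,Z^{(0)})\Bigr). \]
Let $F(t,Z)$ be the trace of the matrix product in this formula. Then $\Tr(\Phi^m)$ is the sum, over all $\nu$ and $\alpha$, of the coefficient of $t^{(p^m-1)\nu}Z^\alpha$ in $F\cdot(Z^{(0)})^\alpha$. Summing over $\nu$ by orthogonality of characters, we get
\[ (p^m-1)^d\Tr(\Phi^m)=\sum_x\Tr\Bigl(f(Z)\mapsto F([x],Z)\,f\bigl(Z^{(0)}([x],Z)\bigr)\Bigr). \]
The operators on the right act on the Tate algebra in $Z$ over $W(\F_{p^m})\otimes_{\Z_p}\cR$.

The map $Z\mapsto Z^{(0)}([x],Z)$ is a contraction. Its fixed point is $\zeta([x])$, and at that point $Z^{(i)}=(\sigma^i\zeta)([x])$. So the value of $F$ there is $\tr w_m([x])$. By the chain rule, the Jacobian there is the transpose of $\sigma((\ev J)_m)([x])$, which has the same characteristic polynomial as $J_{x,m}$.

After we translate the fixed point to the origin, the operator preserves the filtration by order of vanishing. Its trace on the $k$th graded piece is $\tr w_m([x])\cdot\tr\Sym^kJ_{x,m}$. Summing over $k$ gives the formula.
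\end{proof}

We remove the denominators with exterior powers, as in Ruelle~\cite{ruelle} and Wan~\cite[Theorem 1.9]{wan-one}. We then read off integrality from the trace formula, as Coleman did for the $U_p$-operator~\cite{coleman}.

\begin{proposition}\label{prop:L-flat}
If the coefficient ring $R$ has no $p$-torsion and $\tau:G\rightarrow\GL_n(R)$ is continuous, then $L(\Gm^d,\tau,s)$ is meromorphic over $R$.
\end{proposition}

\begin{proof}
We may assume \eqref{eq:inj}. Let $\cR_0$ be given by Lemma~\ref{lemma:banach}, and put $\cR:=\cR_0\otimes_{\Q_p}E$, so that $R_\cO\subset\cR$. Let $W$ be given by Proposition~\ref{prop:generic}. For $0\leq i\leq N$, put
\[ D_i(s):=\det\bigl(1-s\,\tpsi\circ(W\otimes\wedge^iJ)\bigr). \]
Since $\sum_i(-1)^i\tr\wedge^iJ_{x,m}=\det(1-J_{x,m})$, Lemma~\ref{lemma:trace} gives
\begin{equation}\label{eq:product}
L(\Gm^d,\tau,s)=\prod_{i=0}^N\prod_{l=0}^dD_i(p^ls)^{(-1)^{i+d-l+1}\binom dl}.
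\end{equation}

In the formula of Lemma~\ref{lemma:trace}, expand $(1-p^m)^{-d}$ as $\sum_{\nu\in\N^d}p^{m|\nu|}$, and expand $\det(1-J_{x,m})^{-1}$ in symmetric powers. Writing $J_x:=J_{x,\deg x}$ for a closed point $x$, we find
\[ D_i(s)^{(-1)^d}=\prod_{x\in|\Gm^d|}\prod_{\nu\in\N^d}\prod_{k\geq0}\det\Bigl(1-(p^{|\nu|}s)^{\deg x}\,\tau(\Fr_x)\otimes\wedge^iJ_x\otimes\Sym^kJ_x\Bigr). \]
The characteristic polynomial of $J_x$ has coefficients in $\cO$, and its roots have positive valuation. So each factor lies in $1+sR_\cO[s]$, and the product converges coefficientwise in $R_\cO$. Thus $D_i\in1+sR_\cO[\![s]\!]$.

By Lemmas~\ref{lemma:trace} and~\ref{lemma:banach}, the $k$th coefficient of $D_i$ lies in $\fm^{n_k}R_\cO$ with $n_k/k\rightarrow\infty$. By \eqref{eq:product}, the $L$-function is a quotient of two series with this property. Multiply both by the non-trivial $\Gal(E/\Q_p)$-conjugates of the denominator. The new denominator has coefficients in $R$, and therefore so does the new numerator. Since $R_\cO$ is free over $R$, both are Fredholm series over $R$.
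\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may regard $X$ as a variety over $\F_p$. If $q=p^a$, this replaces $L(s)$ by $L(s^a)$. From an identity $B(s)L(s^a)=A(s)$ with $A$ and $B$ Fredholm, we recover one for $L(s)$ by keeping the terms of degree divisible by $a$.

We argue by induction on $d=\dim X$, the case $d=0$ being clear. Geometric representations remain geometric after pullback. A proper closed subset of $X$ is a finite disjoint union of smooth connected varieties of smaller dimension, so we are free to replace $X$ by a dense open subset.

Let $\cE$ be an overconvergent $F$-isocrystal which gives rise to the geometric quotient. After adding a trivial summand, we may assume that it has the slope $0$. By Proposition~\ref{prop:known}, we may assume that its Newton polygon is constant and that there is a finite \'etale map $f:X\rightarrow\A^d$. Then $\tau$ factors through the image of the representation $\rho_0$ attached to the graded piece of slope $0$.

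The overconvergent $F$-isocrystal $f_*\cE$ has constant Newton polygon, and its piece of slope $0$ corresponds to the induced representation $f_*\rho_0$. The representation $f_*\tau$ factors through the image $G$ of $f_*\rho_0$. After enlarging $E$, we are in the setting of \S\ref{sec:rings}. Moreover,
\[ L(f^{-1}(\Gm^d),\tau,s)=L(\Gm^d,f_*\tau,s). \]
This series is meromorphic over each $R/p^j$ by Proposition~\ref{prop:L-torsion}. It is meromorphic over $R/R[p^\infty]$, when that ring is nonzero, by Proposition~\ref{prop:L-flat}. Lemma~\ref{lemma:glue} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:towers}]
Apply Theorem~\ref{thm:main} to the universal character. On a curve, passing to a dense open subset multiplies the $L$-function by a polynomial with constant term $1$.
\end{proof}

We end with a consequence which uses the integrality in Theorem~\ref{thm:towers}. The slope of a zero or pole $s_0$ is $-v(s_0)$, and we count poles with negative multiplicity.

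\begin{corollary}
Let $L(T,s)$ be the $T$-adic $L$-function of a geometric $\Z_p$-tower. Then its reduction $\overline L$ modulo $p$ is meromorphic on the affine line over $\F_p(\!(T)\!)$.

For every $h\geq0$ there is an $\epsilon>0$ with the following property. If $z\in\mathbf C_p$ satisfies $0<v(z)<\epsilon$ and $h'\leq h$, then the number of zeros of $L(z,s)$ of slope at most $h'v(z)$ equals the number of zeros of $\overline L$ of $T$-adic slope at most $h'$.
\end{corollary}

This applies in particular to all characters of sufficiently large finite order.

\begin{proof}
By Theorem~\ref{thm:towers}, it suffices to treat a Fredholm series $\sum a_ks^k$. The first claim holds because $\ord_T(\overline a_k)\geq\ord(a_k)$.

The two counts are the largest $k$ minimizing $v(a_k(z))/v(z)-h'k$ and $\ord_T(\overline a_k)-h'k$, respectively. Both minima are at most $0$. For $v(z)\leq1$, both expressions are at least $\ord(a_k)-hk$, which is positive for $k$ beyond some $k_0$. Let $k\leq k_0$ and take $v(z)$ small. If $\overline a_k\neq0$, the two expressions are equal. If $\overline a_k=0$, both are positive.
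\end{proof}

\appendix
\section{Coefficient rings}\label{appendix}

In this appendix we compare the $\fm$-adic order on a coefficient ring with a Banach norm, and with the orders on two quotients.

\begin{lemma}\label{lemma:banach}
Let $R$ be a coefficient ring without $p$-torsion. There are a commutative Banach $\Q_p$-algebra $\cR_0$, a continuous homomorphism $R\rightarrow\cR_0$ and a constant $C$ such that $\ord(a)\geq v(a)-C$ for all $a\in R$. In particular, $R\rightarrow\cR_0$ is injective.
\end{lemma}

\begin{proof}
A minimal primary decomposition of $(0)$ embeds $R$ in a finite product of quotients. Each has a single associated prime, which does not contain $p$. By the Artin--Rees lemma it suffices to treat each quotient, so we assume that $R$ is of this form.

Extend $p$ to a system of parameters. Then $R$ is finite over a subring $\Lambda=\Z_p[\![T_1,\ldots,T_e]\!]$. Every zero-divisor of $R$ is nilpotent, so $R$ is torsion-free over $\Lambda$. Choose a $\Lambda$-linear injection $\iota:R\rightarrow\Lambda^l$.

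Let $\mathcal T:=\Q_p\langle T_1/p,\ldots,T_e/p\rangle$. Its Gauss valuation restricts to the $\fm_\Lambda$-adic order on $\Lambda$. Put $\cR_0:=R\otimes_\Lambda\mathcal T$, a finite $\mathcal T$-algebra. The map $\cR_0\rightarrow\mathcal T^l$ induced by $\iota$ is bounded, so the $\fm_\Lambda$-adic order of $\iota(a)$ is at least $v(a)-O(1)$. The Artin--Rees lemma for $\iota$, together with $\fm_\Lambda R\subset\fm$, gives the inequality.
\end{proof}

\begin{lemma}\label{lemma:glue}
Let $R$ be a coefficient ring, and choose $j\geq1$ such that $p^j$ kills $I:=R[p^\infty]$. If $L\in1+sR[\![s]\!]$ is meromorphic over $R/p^j$, and over $R/I$ when $I\neq R$, then it is meromorphic over $R$.
\end{lemma}

\begin{proof}
If $I=R$, then $R=R/p^j$ and there is nothing to prove. Otherwise, lift the two denominators to Fredholm series $B_1$ and $B_2$ over $R$, by choosing lifts of the coefficients with the same order. Then $A:=B_1B_2L$ is Fredholm modulo $p^j$ and modulo $I$. Since $I\cap p^jR=0$, the map $R\rightarrow R/p^j\times R/I$ is injective. By the Artin--Rees lemma, $A$ is Fredholm over $R$.
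\end{proof}

\begin{thebibliography}{99}

\bibitem{ambrosi} E.~Ambrosi, \emph{Specialization of N\'eron--Severi groups in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023).

\bibitem{aip} F.~Andreatta, A.~Iovita and V.~Pilloni, \emph{Le halo spectral}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{bellovin} R.~Bellovin, \emph{Galois representations over pseudorigid spaces}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023).

\bibitem{bc} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

\bibitem{cc} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem{coleman} R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997).

\bibitem{crew-f} R.~Crew, \emph{$F$-isocrystals and $p$-adic representations}, in Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46} (1987).

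\bibitem{crew-l} R.~Crew, \emph{$L$-functions of $p$-adic characters and geometric Iwasawa theory}, Invent. Math. \textbf{88} (1987).

\bibitem{dwx} C.~Davis, D.~Wan and L.~Xiao, \emph{Newton slopes for Artin--Schreier--Witt towers}, Math. Ann. \textbf{364} (2016).

\bibitem{dwork60} B.~Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960).

\bibitem{dwork73} B.~Dwork, \emph{Normalized period matrices II}, Ann. of Math. \textbf{98} (1973).

\bibitem{ds} B.~Dwork and S.~Sperber, \emph{Logarithmic decay and overconvergence of the unit root and associated zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{24} (1991).

\bibitem{emerton-kisin} M.~Emerton and M.~Kisin, \emph{Unit $L$-functions and a conjecture of Katz}, Ann. of Math. \textbf{153} (2001).

\bibitem{etesse} J.-Y.~\'Etesse, \emph{Rel\`evement de sch\'emas et alg\`ebres de Monsky--Washnitzer: th\'eor\`emes d'\'equivalence et de pleine fid\'elit\'e}, Rend. Sem. Mat. Univ. Padova \textbf{107} (2002).

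\bibitem{gk} E.~Grosse-Kl\"onne, \emph{On families of pure slope $L$-functions}, Doc. Math. \textbf{8} (2003).

\bibitem{illusie} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{12} (1979).

\bibitem{katz73} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350} (1973).

\bibitem{katz79} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem{kedlaya-covers} K.~Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem{kedlaya-notes} K.~Kedlaya, \emph{Notes on isocrystals}, J. Number Theory \textbf{237} (2022).

\bibitem{lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem{lazda} C.~Lazda, \emph{Incarnations of Berthelot's conjecture}, J. Number Theory \textbf{166} (2016).

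\bibitem{liu-wan} C.~Liu and D.~Wan, \emph{$T$-adic exponential sums over finite fields}, Algebra Number Theory \textbf{3} (2009).

\bibitem{ruelle} D.~Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. \textbf{34} (1976).

\bibitem{serre} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962).

\bibitem{wan96} D.~Wan, \emph{Meromorphic continuation of $L$-functions of $p$-adic representations}, Ann. of Math. \textbf{143} (1996).

\bibitem{wan99} D.~Wan, \emph{Dwork's conjecture on unit root zeta functions}, Ann. of Math. \textbf{150} (1999).

\bibitem{wan-higher} D.~Wan, \emph{Higher rank case of Dwork's conjecture}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{wan-one} D.~Wan, \emph{Rank one case of Dwork's conjecture}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{wan-class} D.~Wan, \emph{Class numbers and $p$-ranks in $\Z_p^d$-towers}, J. Number Theory \textbf{203} (2019); arXiv:1712.02906.

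\bibitem{wan-towers} D.~Wan, \emph{Zeta functions of $\Z_p$-towers of curves}, lecture notes, 2019.

\end{thebibliography}

\end{document}
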